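\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Mb}{\overline M}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Categorical higher genus mirror symmetry]{Higher genus mirror symmetry for the derived category of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Si Li proved that the BCOV partition functions of an elliptic curve are almost holomorphic modular forms whose limits are the Gromov--Witten series of the mirror. We prove this for Costello's categorical B-model, in every genus, for all insertions and all tautological classes, and we give the answer for every splitting of the Hodge filtration. It follows that Li's partition functions, before any limit is taken, are the categorical enumerative invariants of the derived category. The main step holds in every dimension: categorical enumerative invariants are the integrals of a cohomological field theory.
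\end{abstract}
\maketitle

\section{Introduction}

\subsection{Previous results}
Let $E$ be an elliptic curve, and let $\one,\alpha,\beta,\omega$ be a basis of $H^*(E,\C)$ with $\alpha\beta=\omega$ and $\int_E\omega=1$. Throughout, $n\ge1$ and $2g-2+n>0$. For homogeneous classes $\gamma=(\gamma_1,\dots,\gamma_n)$ and a tautological class $\theta$ on $\Mb_{g,n}$, write
\begin{equation}\label{GW}
\sum_{m\ge0}q^m\int_{[\Mb_{g,n}(E,m)]^{\rm vir}}\theta\prod_i{\rm ev}_i^*\gamma_i=\mathcal G_{g,\gamma,\theta}(E_2,E_4,E_6).
\end{equation}
Here the $E_k$ are the Eisenstein series in $q=e^{2\pi i\tau}$, and $\mathcal G_{g,\gamma,\theta}$ is a polynomial of weight $2g-2+\sum\deg\gamma_i$ \cite{OP,OPi}. Since $E$ contains no rational curves, the choice $\theta=\prod\psi_i^{k_i}$ gives the descendant invariants.

There are two mathematical definitions of the higher genus B-model. The first is analytic: the quantization of BCOV theory by Costello and Li \cite{CL}. Let $X_\tau=\C/(\mathbb Z+\mathbb Z\tau)$, with coordinate $w$. The main theorem of Li \cite{Li11} says that the BCOV correlator
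\[
\mathbf F_g^{X_\tau}[\infty][t^{k_1}\check\omega,\dots,t^{k_n}\check\omega]
\]
is an almost holomorphic modular form of weight $2g-2+2n$. It also says that its limit as $\bar\tau\to\infty$ is \eqref{GW} with all $\gamma_i=\omega$ and $\theta=\prod\psi_i^{k_i}$. Other insertions are reached there by Virasoro constraints. Later work gave an explicit quantization \cite{Li23} and holomorphic anomaly equations \cite{LZ}. Li and Wang have now quantized BCOV theory on every compact Calabi--Yau manifold \cite{LW}.

The second definition, due to Costello \cite{Co09}, uses only the derived category and a splitting of the Hodge filtration. It is the one relevant to homological mirror symmetry, and the introduction of \cite{Li11} describes its computation as extremely difficult. C\u ald\u araru, Costello and Tu \cite{CCT,CT24} made it explicit under the name \emph{categorical enumerative invariants} (CEI). The best known results are these.
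\begin{itemize}
\item C\u ald\u araru and Tu \cite{CT20} proved mirror symmetry for the CEI of elliptic curves when $(g,n)=(1,1)$.
\item Tu \cite{Tu} computed the CEI of a point in all genera.
\item Amorim and Tu \cite{AT} proved Morita invariance.
\item Shen and Tu \cite{ST} proved string, dilaton and divisor equations, and the holomorphic anomaly equation for threefolds.
\end{itemize}
To my knowledge, the CEI of genus $g\ge2$ have not been identified with Gromov--Witten or BCOV invariants for any compact Calabi--Yau manifold of positive dimension.

\subsection{New results}
Let $A$ be a smooth, finite-dimensional, unital, $\mathbb Z$-graded cyclic $A_\infty$-algebra over $\C$ of dimension $d$. For example, $A$ may be a model of the derived category of a projective Calabi--Yau $d$-fold. Let $H=HH_*(A)[d]$, with Mukai pairing $\eta$, and give $HH_i(A)$ the cohomological degree $\deg=d-i$.

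By a \emph{CohFT} we mean $S_n$-equivariant maps $\I_{g,n}:H^{\otimes n}\to H^*(\Mb_{g,n})$, $n\ge1$, which satisfy the two gluing axioms of \cite{KM} and
\begin{equation}\label{deg}
\deg\I_{g,n}(\gamma)=2d(g-1)+\textstyle\sum_i\deg\gamma_i .
\end{equation}
No axiom about forgetting points is included.

\begin{main}\label{A}
For every graded splitting $s$ of the Hodge filtration of $A$, the topological conformal field theory of $A$ induces a CohFT $\I$ on $(H,\eta)$. Its product is the pair-of-pants product, and the CEI of $(A,s)$ are
\[
\langle\gamma_1\psi^{k_1},\dots,\gamma_n\psi^{k_n}\rangle^{A,s}_{g}
=\int_{\Mb_{g,n}}\I_{g,n}(\gamma)\prod_i\psi_i^{k_i}.
\]
\end{main}

In particular, CEI satisfy WDVV and the topological recursion relations in every genus.

Let $T=\{(P,Q,R)\in\C^3:Q^3\ne R^2\}$. To $p=(P,Q,R)\in T$ attach
\[
X_p:\ y^2=4x^3-\frac{Q}{12}x+\frac{R}{216},\qquad \frac{dx}{y},\qquad
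\nu_p=\Big(x-\frac P{12}\Big)\frac{dx}{y}\in H^1_{\rm dR}(X_p).
\]
This identifies $T$ with the space of elliptic curves with a volume form and a line $\C\nu_p$ complementary to the Hodge line; compare \cite[Appendix 1]{Ka}. These data give $D^b(X_p)$ a Calabi--Yau structure and a splitting, hence a CohFT $\I^p$. The normalization, and the identification of its state space with $H^*(E)$, are given in \S\ref{setup}.

\begin{main}\label{B}
For all $p=(P,Q,R)\in T$, all $g,n,\gamma$ and all tautological $\theta$,
\begin{equation}\label{eqB}
\int_{\Mb_{g,n}}\theta\cdot\I^p_{g,n}(\gamma)=\mathcal G_{g,\gamma,\theta}(P,Q,R).
\end{equation}
In particular, give $X_\tau$ the form $2\pi i\,dw$ and the complex conjugate splitting. Then:
\begin{enumerate}
\item Every CEI $\langle\gamma_1\psi^{k_1},\dots,\gamma_n\psi^{k_n}\rangle_g$ of $D^b(X_\tau)$ is an almost holomorphic modular form of weight $2g-2+\sum\deg\gamma_i$.
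\item Its limit as $\bar\tau\to\infty$ is the corresponding Gromov--Witten series of $E$. This limit is also the CEI for the monodromy invariant splitting.
\item The two B-models agree at every $\tau$:
\[
\langle\omega\psi^{k_1},\dots,\omega\psi^{k_n}\rangle_g^{D^b(X_\tau)}
=\mathbf F_g^{X_\tau}[\infty][t^{k_1}\check\omega,\dots,t^{k_n}\check\omega].
\]
\end{enumerate}
\end{main}

For example, the genus two invariant $\langle\omega\psi^2\rangle_2$ of $D^b(X_p)$ is $(5P^2+2Q)/5760$. Theorem \ref{B} turns Li's equality between two theories into an equality between three. Li's theorem is used only for part (3).

\subsection{Method and credit}
The field theory of $A$ is defined only on surfaces with at least one input. Lurie \cite{Lu} explained that this restriction can be removed for smooth $A$. As noted in \cite{CCT}, his construction has not been made explicit in the combinatorial model that defines CEI. It is also known that trivializing circle actions leads to Deligne--Mumford space \cite{Tu,De}.

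Our new ingredient is Proposition \ref{ff}. It removes the restriction by an argument about operads, which is automatically compatible with the definition of CEI. It is inspired by the Koszul resolution of \cite{CCT} and the partially directed graphs of \cite{CT24}.

Section \ref{recon} follows the reconstruction of Li, Shen and Zhou \cite{LSZ} (see also \cite{FSZ}), adapted to CohFTs without a unit axiom. The main quoted results are stated as (I1)--(I7).

\section{Categorical enumerative invariants}

Complexes are over $\C$ and homologically graded, with $V[k]_m=V_{m-k}$. Put $\Lambda=\C[B]/(B^2)$ with $|B|=1$. A \emph{paired complex} is a dg $\Lambda$-module $(L,b,B)$ with a graded symmetric chain map $\eta:L\otimes L\to\C[2d]$ such that $\eta(B\otimes1)=\eta(1\otimes B)$. Maps of paired complexes are $\Lambda$-linear chain maps that preserve $\eta$.

\subsection{Two kinds of operads}
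A \emph{framed modular operad} $M$ consists of complexes $M(g,S)$, for nonempty finite sets $S$ with $2g-2+|S|>0$, which are functorial in bijections and carry actions of $\Lambda^{\otimes S}$. It has the gluing maps $c_{ij}$ of a modular operad \cite{GK}, whenever a leg remains. These commute with the operators $B_k$ on the remaining legs and satisfy $c_{ij}B_i=c_{ij}B_j$. We use two examples:
\[
\mathbb M(g,S)=C_*(M^{\rm fr}_{g,S}),\qquad \E_L(g,S)=L^{\otimes S}[2d(g-1)].
\]
The first consists of normalized chains on the moduli spaces of smooth curves with framed points. In the second, $L$ is a paired complex and gluing is contraction with $\eta$.

A \emph{positive properad} is a genus-graded dg properad $\mathcal P(g;k,l)$, with $k\ge1$ inputs, $l\ge0$ outputs and $2g-2+k+l\ge0$. Its \emph{annular part} consists of the types $(0;1,1)$ and $(0;2,0)$. The rest is its \emph{stable part}. Let $\mathsf A$ be the properad of annuli:
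\[
\mathsf A(0;1,1)=\Lambda,\qquad \mathsf A(0;2,0)=\C\mu\oplus\C\,\mu(B\otimes1),
\]
where $\mu$ is symmetric of degree $0$ and $\mu(B\otimes1)=\mu(1\otimes B)$. A \emph{directed operad} is a positive properad with annular part $\mathsf A$. Its morphisms are required to be the identity on $\mathsf A$.

A framed modular operad $M$ gives a directed operad $UM$ with stable part $UM(g;k,l)=M(g,k+l)$. Here $\mu$ acts by gluing two outputs, or by renaming an output as an input.

A paired complex $L$ gives a directed operad $\End_L$ with stable part $\Hom(L^{\otimes k},L^{\otimes l})[2d(g-1+k)]$. Contraction with $\eta$ defines a morphism
\[
j:U\E_L\to\End_L .
\]
By the K\"unneth formula, $j$ is a quasi-isomorphism if $H_*(L)$ is finite-dimensional and $\eta$ is nondegenerate on it.

Let $\mathbb G$ be the directed operad of black-and-white ribbon graphs.

\smallskip\noindent
\textbf{(I1)} \cite{Co07,KS,WW,ES}; see \cite{CCT}. \emph{The positive properads $U\mathbb M$ and $\mathbb G$ are weakly equivalent, by an equivalence that is the identity on the homology of annuli and preserves point classes. The shifted normalized Hochschild complex $L=C_*(A)[d]$, with the Connes operator and the Mukai pairing, is a paired complex. There is a morphism $\rho:\mathbb G\to\End_L$, the topological conformal field theory of $A$. The space $H=H_*(L)$ is finite-dimensional and $\eta$ is nondegenerate on it \cite{Sh}. The pair-of-pants product on $H$ has as its unit the class $[\Omega]$ of the Calabi--Yau structure.}

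\subsection{The definition}\label{def}
Put $M_u(g,S)=M(g,S)[u_i^{-1}:i\in S]$, with differential $\partial+\sum u_iB_i$. Here $|u_i|=-2$ and positive powers of $u_i$ are set to zero. Define $\mathcal P_u$ in the same way. The constructions of \cite[\S2]{CCT} give dg Lie algebras which, up to degree shifts, are
\begin{align*}
\g(M)&=\prod_{g,n}M_u(g,n)_{S_n}\,\hbar^g\lambda^{2g-2+n},\\
\hat\g(\mathcal P)&=\prod_{g,k,l}\big(\mathcal P_u(g;k,l)\otimes{\rm sgn}_k\big)_{S_k\times S_l}\,\hbar^g\lambda^{2g-2+k+l}.
\end{align*}
The products run over stable types. The brackets and the extra terms in the differentials are built from gluings, with one $B$ on each new edge, and from the operation that turns an output into an input.

We need only that $\g$ and $\hat\g$ are functors, and that turning one output into an input is a natural morphism $\bar\iota:\g(M)\to\hat\g(UM)$. Both functors send quasi-isomorphisms to quasi-isomorphisms in each power of $\lambda$, as one sees by filtering by $g$, by $k$ and by the pole order in the $u_i$. Hence their sets of Maurer--Cartan elements modulo gauge are functors on the homotopy categories.

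\smallskip\noindent
\textbf{(I2)} \cite{Co09,CCT}. \emph{There are Maurer--Cartan elements $\V\in\g(\mathbb M)$ with $\V_{0,3}=\frac16{\rm pt}$, and $\hat\V\in\hat\g(\mathbb G)$ with $\hat\V_{0,1,2}=\frac12{\rm pt}$. Each is unique up to gauge. For $L$ as in {\rm(I1)}, the map $j\bar\iota:\g(\E_L)\to\hat\g(\End_L)$ is a quasi-isomorphism.}

\smallskip
Thus there is a unique gauge class $\mathcal S$ in $\g(\E_L)$ with
\begin{equation}\label{S}
j\bar\iota(\mathcal S)=\rho(\hat\V)\quad\text{up to gauge.}
\end{equation}

A graded \emph{splitting} is a degree zero map $s:H\to H_*(L[[u]],b+uB)$, represented by cycles $s(x)=\sum_k s_k(x)u^k$, such that $[s_0(x)]=x$ and
\begin{equation}\label{lag}
\sum_{a+c=k}(-1)^c\eta(s_a(x),s_c(y))=0\qquad(k>0).
\end{equation}

The Fock complex is $\Sym(L[u^{-1}])[\hbar]$ with differential $b+uB+\hbar\Delta$, where $\Delta$ contracts two $u^0$-coefficients with $\eta(B\otimes1)$. An element of $L((u))$ acts on it. Its part in $L[u^{-1}]$ acts by multiplication. Its part in $uL[[u]]$ acts by $\hbar$ times the derivation given by the residue pairing, which pairs $xu^{k+1}$ with $yu^{-k}$ to give $\pm\eta(x,y)$.

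A splitting, extended linearly in $u^{-1}$, gives an isomorphism from $\Sym(H[u^{-1}])[\hbar]$ to the homology of the Fock complex:
\[
\Theta_s(x_1\cdots x_n)=s(x_1)\cdots s(x_n)\cdot1 .
\]
Extend scalars to $\C[\hbar^{\pm1}][[\lambda]]$. Then $e^{\mathcal S/\hbar}$ is a cycle, and its class depends up to a scalar only on the gauge class of $\mathcal S$. The CEI \cite{Co09,CT24} are the tensors $F_{g,n}\in\Sym^n(H[u^{-1}])$ for which $F=\sum F_{g,n}\hbar^g\lambda^{2g-2+n}$ satisfies
\begin{equation}\label{F}
\Theta_s(e^{F/\hbar})=(\text{scalar})\cdot[e^{\mathcal S/\hbar}].
\end{equation}

Write $x^{\rm sym}$ for the sum of all $n!$ permutations of $x$. The number $\langle\gamma_1\psi^{k_1},\dots,\gamma_n\psi^{k_n}\rangle_g$ is the pairing of $\gamma_1\otimes\dots\otimes\gamma_n$ with the coefficient of $\prod(\epsilon u_i)^{-k_i}$ in $F_{g,n}^{\rm sym}$. The sign $\epsilon$ is the one in (I3) below. This is the convention in which the CEI of a point are the $\psi$-integrals.

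\subsection{Compactification}
Tu's Feynman compactification of a framed modular operad $M$ is
\[
\mathsf CM(g,n)=\bigoplus_\Gamma\Big(\bigotimes_vM_u(g_v,S_v)\Big)_{\Aut\Gamma}[2|E(\Gamma)|].
\]
The sum is over stable graphs of type $(g,n)$, and $S_v$ is the set of half-edges at $v$. The differential is the internal one plus the sum of the contractions of edges, each with a $B$ inserted.

The complexes $\mathsf CM(g,n)$ form a modular operad. Gluing legs $i$ and $j$ is a sum of two terms. The first applies $c_{ij}$ to the coefficient of $u_i^0u_j^0$. The second creates a new edge and multiplies by $u_i+u_j$.

\smallskip\noindent
\textbf{(I3)} \cite[Theorem B and the proof of Theorem A]{Tu}. \emph{There is an isomorphism of modular operads $H_*(\mathsf C\mathbb M(g,n))\cong H_*(\Mb_{g,n})$. Under it, $\epsilon u_i$ acts as cap product with $\psi_i$, for a universal sign $\epsilon$. The fundamental class is represented by}
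\begin{equation}\label{fund}
\sum_\Gamma\frac1{|\Aut\Gamma|}\bigotimes_v\V^{\rm sym}_{g_v,|S_v|}.
\end{equation}

\section{Removing the positive boundary condition}

Let $\Gamma$ be a graph with set of legs $S$, and let $I\subset S$. Call a set $J$ of half-edges \emph{$I$-admissible} if the following hold.
\begin{enumerate}
\item $J\cap S_v\neq\emptyset$ for every vertex $v$.
\item $J\cap S\subset I$.
\item For each $h\in J$ that belongs to an edge, draw an arrow along that edge towards the vertex of $h$. These arrows form no oriented cycle.
\end{enumerate}
By (3), $J$ contains no half of a loop, and never both halves of an edge.

Framed modular operads are the algebras over a coloured dg operad. Its colours are the pairs $(g,S)$. Its operations are the connected stable graphs $\Gamma$, tensored with $\Lambda(\Gamma)=\Lambda^{\otimes(E(\Gamma)\sqcup S)}$.

Directed operads have a similar description. A composition in a properad is indexed by a connected directed graph without oriented cycles. Absorb the annular vertices into the edges and legs. A vertex $\mu$ then either joins two outputs, giving an undirected edge, or turns an output leg into an input leg. Every edge and leg is left with an element of $\Lambda$.

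So directed operads are the algebras over a coloured dg operad $\mathcal D$. Its colours are the stable triples $(g,S,I)$, where $\emptyset\ne I\subset S$ is the set of inputs. Its operations with target $(g,S,I)$ are the pairs $(\Gamma,J)$ with $J$ an $I$-admissible set, tensored with $\Lambda(\Gamma)$. The source colours are the $(g_v,S_v,J\cap S_v)$. The functor $U$ is restriction along the map that forgets $I$ and $J$.

We use standard facts about algebras over coloured dg operads in characteristic zero \cite{Hi,PS}.
\begin{itemize}
\item They form a model category in which the weak equivalences are the quasi-isomorphisms and the fibrations are the surjections.
\item For cofibrant $M$, the derived mapping space is $\Map(M,N)=\Hom(M,N\otimes\Omega^*(\Delta^\bullet))$.
\item Homotopy colimits of simplicial objects are computed on the underlying complexes.
\item Restriction along a quasi-isomorphism of operads is an equivalence of homotopy categories.
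\end{itemize}

Let $\Delta^S$ be the simplex with vertex set $S$. Let $K(\Gamma,I)\subset\prod_v\Delta^{S_v}$ be the union of the faces $\prod_v\Delta^{J\cap S_v}$, over all $I$-admissible $J$. A subset of an admissible set is admissible as soon as it satisfies (1). So the face poset of $K(\Gamma,I)$ is the poset of admissible sets.

\begin{lem}\label{contr}
If every component of $\Gamma$ has a leg in $I$, then $K(\Gamma,I)$ is contractible.
\end{lem}
\begin{proof}
We use induction on the number of vertices. For the empty graph the poset is a point. Otherwise choose $\ell\in I$, attached to a vertex $v$, and put $r(J)=(J\setminus S_v)\cup\{\ell\}$. The maps $J\mapsto J\cup\{\ell\}$ and $r$ preserve admissibility and inclusions, and
\[
J\subset J\cup\{\ell\}\supset r(J).
\]
Hence the poset is homotopy equivalent to the image of $r$. This image consists of the admissible $J$ with $J\cap S_v=\{\ell\}$.

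For such $J$ no arrow points to $v$, so no oriented cycle can pass through $v$. Delete $v$ and its half-edges to get a graph $\Gamma'$. Let $I'$ consist of $I\setminus S_v$ and all the newly created legs. Then $J\mapsto J\setminus\{\ell\}$ identifies the image of $r$ with the poset of $I'$-admissible sets in $\Gamma'$. Every component of $\Gamma'$ has a leg in $I'$, so this poset is contractible.
\end{proof}

\begin{prop}\label{ff}
For all framed modular operads $M$ and $N$, the map $\Map(M,N)\to\Map(UM,UN)$ is a weak equivalence. In particular, $U$ is fully faithful on homotopy categories.
\end{prop}
\begin{proof}
First let $M=\mathsf FV$ be free on a collection of complexes $V(g,S)$, functorial in bijections. It is cofibrant, and
\[
\mathsf FV(g,S)=\bigoplus_\Gamma\big(\Lambda(\Gamma)\otimes V(\Gamma)\big)_{\Aut\Gamma},\qquad V(\Gamma)=\bigotimes_vV(g_v,S_v).
\]

We construct a cofibrant resolution $\mathsf RV$ of $U\mathsf FV$. As a graded $\mathcal D$-algebra it is free on generators $e_J\otimes x$ of colour $(g,S,J)$. Here $x\in V(g,S)$, and $e_J$ is the oriented top cell of $\Delta^J$, of degree $|J|-1$. Let $\iota_h$ be the unary operation that turns the output $h$ into an input. Put
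\[
\partial(e_J\otimes x)=\sum_{h\in J}\pm\,\iota_h(e_{J\setminus h}\otimes x)+(-1)^{|J|-1}e_J\otimes\partial x,
\]
with the signs of the simplicial boundary and $e_\emptyset=0$. The $\iota_h$ commute, so $\partial^2=0$. Attaching the generators in order of $|J|$ shows that $\mathsf RV$ is cofibrant.

Substituting $\iota_h$ into the operation $(\Gamma,J)$ gives $(\Gamma,J\setminus h)$. Therefore, as complexes,
\[
\mathsf RV(g,S,I)=\bigoplus_\Gamma\big(C_*^{\rm cell}K(\Gamma,I)\otimes\Lambda(\Gamma)\otimes V(\Gamma)\big)_{\Aut\Gamma}.
\]
Define $\mathsf RV\to U\mathsf FV$ by sending $e_J\otimes x$ to $x$ if $|J|=1$, and to zero otherwise. On each summand this is the augmentation of $C_*^{\rm cell}K(\Gamma,I)$. By Lemma \ref{contr} it is a quasi-isomorphism.

The $\iota_h$ act as identities on $UN$. So a morphism $\mathsf RV\to UN$ is the same as an equivariant family of chain maps
\[
C^{\rm cell}_*(\Delta^S)\otimes V(g,S)\to N(g,S).
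\]
A morphism $\mathsf FV\to N$ is an equivariant family of chain maps $V(g,S)\to N(g,S)$. The same holds with $N\otimes\Omega^*(\Delta^\bullet)$ in place of $N$. The map of mapping spaces is induced by the augmentation $C^{\rm cell}_*(\Delta^S)\to\C$, which is an equivariant chain homotopy equivalence. This proves the proposition for $M=\mathsf FV$.

For general $M$, take the bar resolution $\mathsf F^{\bullet+1}M\to M$. It has an extra degeneracy on underlying complexes. Hence $M$ is the homotopy colimit of $\mathsf F^{\bullet+1}M$, and $UM$ is the homotopy colimit of $U\mathsf F^{\bullet+1}M$. The map in question is then a homotopy limit of weak equivalences.
\end{proof}

The equivalence in (I1) need not preserve annuli strictly. The next lemma deals with this.

\begin{lem}\label{strict}
There is an isomorphism $e:U\mathbb M\to\mathbb G$ in the homotopy category of directed operads that preserves point classes.
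\end{lem}
\begin{proof}
Build a cofibrant resolution $a:\mathcal P\to U\mathbb M$ of positive properads as follows. Start with the free properad on $B$ and a symmetric $\mu$. Its map to $\mathsf A$ is surjective, and bijective in degree $0$. So attaching annular cells of degree at least $2$ gives a resolution $\tilde{\mathsf A}\to\mathsf A$. Then attach stable cells. These do not change the annular part, because $2g-2+k+l$ is additive and nonnegative.

The equivalence of (I1) is represented by a quasi-isomorphism $a':\mathcal P\to\mathbb G$. Since $\mathsf A$ has zero differential, $a$ and $a'$ agree on $B$ and $\mu$. Both vanish on the other annular generators, since $\mathsf A$ lies in degrees $0$ and $1$. So $a=a'$ on $\tilde{\mathsf A}$.

The stable part of $\mathcal P$ is an algebra over a coloured operad $\tilde{\mathcal D}$ defined like $\mathcal D$. In it, undirected edges and legs in $I\setminus J$ are decorated by $\tilde{\mathsf A}(0;2,0)$. All other edges and legs are decorated by $\tilde{\mathsf A}(0;1,1)$. The map $\tilde{\mathcal D}\to\mathcal D$ is a quasi-isomorphism, and $a,a'$ give quasi-isomorphisms of $\tilde{\mathcal D}$-algebras. Restriction along $\tilde{\mathcal D}\to\mathcal D$ is an equivalence of homotopy categories, so $a'a^{-1}$ defines $e$.
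\end{proof}

\section{Proof of Theorem \ref{A}}

Regard $(H,\eta)$ as a paired complex with $b=B=0$. It has the tautological splitting $x\mapsto x$.

\begin{lem}\label{zig}
There is a zigzag of quasi-isomorphisms of paired complexes between $L$ and $H$ that induces the identity on $H$ and carries $s$ to the tautological splitting.
\end{lem}
\begin{proof}
Let $W$ be the free $\Lambda$-module on generators $w_k$ of degree $2k$, $k\ge0$, with $\partial w_k=-Bw_{k-1}$ and $w_{-1}=0$. It resolves the trivial module. Put $L'=W\otimes H$. We have two $\Lambda$-linear quasi-isomorphisms
\[
\sigma:L'\to L,\quad w_k\otimes x\mapsto s_k(x),\qquad\qquad
\pi:L'\to H,\quad w_k\otimes x\mapsto\delta_{k0}\,x .
\]
They carry the cycle $\sum_k(w_k\otimes x)u^k$ to $s(x)$ and to $x$ respectively.

For a dg $\Lambda$-module $Y$, let $N(Y)$ be the quotient of $Y\otimes Y$ by the image of $B\otimes1-1\otimes B$ and by the action of $S_2$. Pairings on $Y$ are exactly chain maps $N(Y)\to\C[2d]$.

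The complex $(W\otimes W)/{\rm im}(B\otimes1-1\otimes B)$ has basis $w_a\otimes w_c$ and $y_{a,c}=Bw_a\otimes w_c$. Its differential is
\[
\partial(w_a\otimes w_c)=-y_{a-1,c}-y_{a,c-1}.
\]
So its homology has basis $z_k=\sum_{a+c=k}(-1)^cw_a\otimes w_c$, and the classes $z_k\otimes x\otimes y$ span $H_*N(L')$. By \eqref{lag}, both $\sigma^*\eta$ and $\pi^*\eta$ take the value $\delta_{k0}\eta(x,y)$ on these classes. Hence $\pi^*\eta-\sigma^*\eta=h\circ\partial$ for some functional $h$ on $N(L')$.

Let $L''=C^{\rm cell}_*(\Delta^1)\otimes L'$ be the cylinder, with inclusions $i_0,i_1$ and projection $r$. The map $(i_0,i_1):N(L')\oplus N(L')\to N(L'')$ is injective, because $L''=L'\oplus L'\oplus L'[1]$ as a graded $\Lambda$-module. Extend $(0,h)$ to a functional $\tilde h$ on $N(L'')$, and give $L''$ the pairing $r^*\sigma^*\eta+\tilde h\circ\partial$. Then
\[
L\xleftarrow{\ \sigma\ }(L',\sigma^*\eta)\xrightarrow{\ i_0\ }L''\xleftarrow{\ i_1\ }(L',\pi^*\eta)\xrightarrow{\ \pi\ }H
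\]
is a zigzag of quasi-isomorphisms of paired complexes. It matches the splittings, because $i_0$ and $i_1$ are $\Lambda$-linearly homotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{Step 1: a morphism of modular operads.} By Proposition \ref{ff} there is a morphism $\phi:\mathbb M\to\E_L$ in the homotopy category with $j\circ U\phi=\rho\circ e$. The Maurer--Cartan class $e\bar\iota(\V)$ has leading term $\frac12{\rm pt}$, so it is the class of $\hat\V$ by (I2). Naturality of $\bar\iota$ gives
\[
j\bar\iota(\phi\V)=j\,(U\phi)\,\bar\iota(\V)=\rho\,e\,\bar\iota(\V)=\rho(\hat\V).
\]
By \eqref{S}, $\phi\V=\mathcal S$.

\emph{Step 2: passing to homology.} Lemma \ref{zig} gives an isomorphism $\chi:\E_L\to\E_H$ in the homotopy category. The construction \eqref{F} is natural for quasi-isomorphisms of paired complexes that match the splittings. So $F$ can be computed from $\chi\mathcal S$ on $H$. There $\Theta$ is the identity, and $\g(\E_H)$ has zero differential and zero bracket. Hence $\chi\phi\V=F$.

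Represent $\chi\phi$ by actual morphisms
\[
\mathbb M\xleftarrow{\ a\ }M\xrightarrow{\ z\ }\E_H ,
\]
with $a$ a surjective quasi-isomorphism. Lift $\V$, order by order in $\lambda$, to a Maurer--Cartan element $\tilde\V\in\g(M)$. Then $z\tilde\V=F$.

\emph{Step 3: compactifying.} Filtering by the number of edges shows that $\mathsf Ca$ is a quasi-isomorphism. Define
\[
Z:\mathsf CM(g,n)\to H[u^{-1}]^{\otimes n}[2d(g-1)]
\]
to be $z$ on the summand of the graph without edges, and zero on the other summands. This is a chain map, because the differential and $B$ vanish on $H$. It commutes with the $u_i$. By (I3) we may regard $Z$ as a map on $H_*(\Mb_{g,n})$.

Let $Z^0$ be the coefficient of $u_1^0\cdots u_n^0$ in $Z$. Of the two terms in a gluing map of $\mathsf CM$, the second creates an edge and is killed by $Z$. The first is $c_{ij}$ on the coefficient of $u_i^0u_j^0$, and $z$ commutes with $c_{ij}$. So
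\[
Z^0:H_*(\Mb_{g,n})\to H^{\otimes n}[2d(g-1)]
\]
is a morphism of modular operads. Dualizing with $\eta$ gives a CohFT $\I$, and the degree shift gives \eqref{deg}. By the definition of $\phi$, its product is the pair-of-pants product.

Finally, the cycle \eqref{fund} formed from $\tilde\V$ represents $[\Mb_{g,n}]$. Its summand without edges is $\tilde\V^{\rm sym}_{g,n}$, so $Z[\Mb_{g,n}]=F_{g,n}^{\rm sym}$. The coefficient of $\prod(\epsilon u_i)^{-k_i}$ in $F_{g,n}^{\rm sym}$ is therefore
\[
Z^0\Big(\prod_i(\epsilon u_i)^{k_i}[\Mb_{g,n}]\Big)=Z^0\Big(\prod_i\psi_i^{k_i}\cap[\Mb_{g,n}]\Big).\qedhere
\]
\end{proof}

\section{CohFTs of elliptic type}\label{recon}

Call a CohFT \emph{of elliptic type} if $d=1$, its state space is $H^*(E)$ with the intersection pairing, and its product is the cup product. We allow coefficients in any commutative $\C$-algebra. Put
\[
f_k=\int_{\Mb_{1,k+1}}\I_{1,k+1}(\omega,\dots,\omega),\qquad k\ge0 .
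\]
Gromov--Witten theory of $E$ is an example over $\C[[q]]$, with $f_k=(q\partial_q)^k(-E_2/24)$ \cite{OP}. We use two results on tautological classes.

\smallskip\noindent
\textbf{(I4)} \cite[Proposition 2]{FP}. \emph{For $n\ge1$, every monomial in $\psi$ and $\kappa$ classes of degree at least $\max(g,1)$ on $\Mb_{g,n}$ is a linear combination of decorated strata whose graphs have at least one edge.}

\smallskip\noindent
\textbf{(I5)} \cite{BP}; see also \cite{LSZ}. \emph{There is a codimension two relation on $\Mb_{2,3}$ each of whose terms either has a genus two vertex with a decoration of degree at most one, or is an undecorated graph with two edges. Up to a common factor, and with automorphism factors included, the following three graphs have total coefficients $\frac{12}5$, $-\frac{18}5$ and $\frac1{10}$:}
\begin{enumerate}
\item[(a)] \emph{a chain of vertices of genera $1,0,1$, with $0,1,2$ markings;}
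\item[(b)] \emph{the same chain, with $1,1,1$ markings;}
\item[(c)] \emph{a genus one vertex with two markings, joined by two edges to a genus zero vertex with one marking.}
\end{enumerate}

\smallskip
By \eqref{deg}, a class of complex degree $m$ pairs nontrivially with $\I_{g,n}(\gamma)$ only if
\begin{equation}\label{m}
m=2g-2+\sum_i\big(1-\tfrac12\deg\gamma_i\big)\ \ge\ 2g-2 .
\end{equation}

\begin{lem}\label{g0}
For a CohFT of elliptic type, $\int_{\Mb_{0,n}}\I_{0,n}(\gamma)=0$ for all $n\ge4$.
\end{lem}
\begin{proof}
Write $\langle\gamma\rangle$ for this integral. It vanishes if an odd basis element is repeated. By \eqref{m}, the only remaining cases are
\[
a=\langle\one,\one,\omega^{\otimes(n-2)}\rangle,\qquad a'=\langle\one,\alpha,\beta,\omega^{\otimes(n-3)}\rangle .
\]
Use induction on $n$, and apply the WDVV relation $(12|34)=(13|24)$ on $\Mb_{0,n+1}$. By induction, only splittings with a three-pointed side contribute.

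Take $\one,\one,\omega,\omega$ as the first four insertions and $\one,\omega^{\otimes(n-4)}$ as the rest. The relation reads $a=2a$. Next take $\one,\one,\alpha,\beta$ and $\omega^{\otimes(n-3)}$. It reads $a'+a=2a'$. So $a=a'=0$.
\end{proof}

\begin{lem}\label{univ}
For each $(g,\gamma,\theta)$ with $\theta$ tautological, there is a polynomial $\Pi$ such that $\int\theta\cdot\I_{g,n}(\gamma)=\Pi(f_0,f_1,\dots)$ for every CohFT of elliptic type.
\end{lem}
\begin{proof}
Use induction on $3g-3+n$. We may take $\theta$ to be a decorated stratum and the $\gamma_i$ to be basis elements. If the graph has an edge, the gluing axioms express the integral through integrals over smaller moduli spaces, each with at least one marking.

Otherwise $\theta$ is a monomial in $\psi$ and $\kappa$ classes, and we may assume that its degree $m$ satisfies \eqref{m}. If $m\ge\max(g,1)$, then (I4) reduces us to the previous case. This always happens for $g\ge2$, since then $2g-2\ge g$.

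There remains the case $m=0$, $g\le1$. For $g=0$ the integral is a triple intersection number or zero, by Lemma \ref{g0}. For $g=1$, equation \eqref{m} forces all $\gamma_i=\omega$, and we get $f_{n-1}$. No step depends on the CohFT.
\end{proof}

\begin{lem}\label{chazy}
For a CohFT of elliptic type, $f(t)=\sum_k f_kt^k/k!$ satisfies the Chazy equation
\begin{equation}\label{ch}
f'''+24ff''-36(f')^2=0 .
\end{equation}
\end{lem}
\begin{proof}
Pull (I5) back to $\Mb_{2,3+r}$ and integrate against $\I_{2,3+r}(\omega,\dots,\omega)$. Terms with a genus two vertex vanish by \eqref{m}.

Consider a nonzero undecorated term. Its genus zero vertices are trivalent, by Lemma \ref{g0}. Its genus one vertices have only $\omega$ as insertions, by \eqref{m}. An edge at a genus one vertex therefore carries $\one$ at its other end, and that end is on a genus zero vertex.

The graphs with two edges that meet these conditions are (a), (b), (c) and one more: a genus one vertex joined to a genus zero vertex with a loop. This last graph has as a factor the superdimension of $H^*(E)$, which is zero.

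The $r$ new markings must lie on genus one vertices. So (a), (b) and (c) contribute the $r$-th derivatives at $t=0$ of $ff''$, $(f')^2$ and $f'''$. The coefficients in (I5) give \eqref{ch}.
\end{proof}

Let $D$ be Ramanujan's derivation of $\C[P,Q,R]$:
\[
DP=\frac{P^2-Q}{12},\qquad DQ=\frac{PQ-R}3,\qquad DR=\frac{PR-Q^2}2 .
\]
It becomes $q\partial_q$ under the injective substitution $(P,Q,R)=(E_2,E_4,E_6)$. Put $\varphi_k=D^k(-P/24)$.

\begin{prop}\label{point}
For a CohFT of elliptic type over $\C$, there is a unique $p'\in\C^3$ with $f_k=\varphi_k(p')$ for $k=0,1,2$. For all $g,\gamma$ and all tautological $\theta$,
\[
\int\theta\cdot\I_{g,n}(\gamma)=\mathcal G_{g,\gamma,\theta}(p').
\]
\end{prop}
\begin{proof}
The polynomials
\[
\varphi_0=-\frac P{24},\qquad\varphi_1=-\frac{P^2-Q}{288},\qquad\varphi_2=-\frac{P^3-3PQ+2R}{1728}
\]
define an automorphism of $\C^3$. This gives $p'$.

Equation \eqref{ch} is a recursion that determines all $f_k$ from $f_0,f_1,f_2$. Lemma \ref{chazy} applied to Gromov--Witten theory shows that the $\varphi_k$ satisfy the same recursion. Hence $f_k=\varphi_k(p')$ for all $k$.

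Lemma \ref{univ} applied to Gromov--Witten theory gives $\mathcal G_{g,\gamma,\theta}=\Pi(\varphi_0,\varphi_1,\dots)$. Evaluating at $p'$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{B}}

It remains to show that $\I^p$ is of elliptic type and that $p'=p$. We use the following properties of the CEI of a projective Calabi--Yau manifold $X$ with volume form $\Omega$ and graded splitting $s$. Let $\nabla$ be Getzler's connection on periodic cyclic homology.

\smallskip\noindent
\textbf{(I6)} \emph{The CEI depend only on the isomorphism class of $(X,\Omega,s)$ \cite{AT}. Replacing $\Omega$ by $a\Omega$ multiplies $F_{g,n}$ by $a^{2-2g-n}$ \cite[\S9.1]{CT24}. The construction works over a base, so the CEI are regular functions in algebraic families of triples \cite[\S2]{ST}.}

\smallskip\noindent
\textbf{(I7)} The divisor equation \cite{ST}, written in a flat frame. \emph{Consider a family of triples over a disc with coordinate $t$. Suppose that $H$ has a frame $(e_a)$, containing $[\Omega]$, with $u\nabla_{\partial_t}s(e_a)\in s(H)$ for all $a$. Let $\zeta\in H$ be the contraction of the Kodaira--Spencer class of $\partial_t$ with $\Omega$, so that $s(\zeta)=\epsilon'u\nabla_{\partial_t}\Omega$ for a universal sign $\epsilon'$. Then}
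\[
\langle\zeta,e_{a_1},\dots,e_{a_n}\rangle_g=\partial_t\langle e_{a_1},\dots,e_{a_n}\rangle_g .
\]

Shen and Tu prove the divisor equation in the general setting of cyclic $A_\infty$-algebras, before they specialize to threefolds. We need it only for $g=1$ and $n\le3$.

\subsection{The state space}\label{setup}
For $X=X_p$, the Hochschild--Kostant--Rosenberg theorem gives
\[
HH_1=H^0(\Omega^1_X),\qquad HH_0=H^0(\mathcal O_X)\oplus H^1(\Omega^1_X),\qquad HH_{-1}=H^1(\mathcal O_X).
\]
These have cohomological degrees $0,1,2$. For degree reasons $HC^-_1=HH_1$ and $HC^-_0=HH_0$.

The comparison between cyclic and de Rham theory, recalled in \cite{ST}, identifies $HC^-_{-1}$ with $H^1_{\rm dR}(X)$. It sends $u\cdot dx/y$ to $dx/y$, and $\nabla$ to the Gauss--Manin connection. A graded splitting is thus a line complementary to the Hodge line. Condition \eqref{lag} is automatic, by degree and by the symmetry of $\eta$. Let $s$ be the splitting given by $\C\nu_p$.

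Up to sign, the Mukai pairing of $HH_1$ with $HH_{-1}$ is Serre duality \cite{Ra}. So the pairing of $dx/y$ with the image $[\nu_p]\in H^1(\mathcal O_X)$ is a nonzero constant, independent of $p$. Put
\[
\Omega=c\,\frac{dx}y,\qquad\one=[\Omega],\qquad\omega=\epsilon'c\,[\nu_p],
\]
where the constant $c$ is chosen once and for all so that $\eta(\one,\omega)=1$. This is the usual normalization of the Yukawa coupling to $1$, and it absorbs the sign conventions.

Let $\alpha,\beta$ be any basis of $HH_0$ with $\eta(\alpha,\beta)=1$. By (I1), $\one$ is the unit. The grading and the pairing then force the product to be that of $H^*(E)$. So $\I^p$ is of elliptic type.

By Theorem \ref{A}, the numbers $f_k(p)$ are CEI. By (I6), they are regular functions on $T$.

\subsection{Two families}
The pair $(X_\tau,2\pi i\,dw)$ has Weierstrass coordinate $x=\wp(w)/(2\pi i)^2$, and $(Q,R)=(E_4,E_6)$. Recall that $\int_0^1\wp\,dw=-\pi^2E_2/3$, along a path avoiding the poles. With Legendre's relation, this shows that the periods of $\nu_p$ along $1$ and $\tau$ are
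\[
\frac{2\pi i}{12}(E_2-P)\qquad\text{and}\qquad1+\frac{2\pi i\tau}{12}(E_2-P).
\]

For $P=E_2^*=E_2-3/(\pi\,{\rm Im}\,\tau)$, these are the periods of $\frac{i}{2\,{\rm Im}\,\tau}\,d\bar w$. So the point $(E_2^*,E_4,E_6)$ gives the complex conjugate splitting.

For $P=E_2$ the periods are $(0,1)$. So the point $p(\tau)=(E_2,E_4,E_6)$ gives the splitting invariant under $\tau\mapsto\tau+1$. The periods of $dx/y$ are $(2\pi i,2\pi i\tau)$. With $t=2\pi i\tau$, along $p(\tau)$ we therefore have
\[
\nabla_{\partial_t}(dx/y)=\nu_{p(\tau)},\qquad\nabla_{\partial_t}\nu_{p(\tau)}=0 .
\]
Choose $\alpha,\beta$ flat. Then $\one,\alpha,\beta,\omega$ is a frame as in (I7), and $\zeta=\omega$. Hence $f_{k+1}(p(\tau))=q\partial_qf_k(p(\tau))$. The points $p(\tau)$ are Zariski dense in $T$, so
\begin{equation}\label{div}
f_{k+1}=Df_k\quad\text{on }T,\qquad k=0,1,2 .
\end{equation}

\subsection{The one-point function}
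The next lemma recovers the result of \cite{CT20}, by an argument with no calculation in the $A_\infty$-algebra.

\begin{lem}\label{f0}
$f_0=-P/24$.
\end{lem}
\begin{proof}
We first find the dependence on $P$. By Theorem \ref{A},
\[
F_{0,3}=\tfrac12\,\one\cdot\omega\cdot\omega\pm\omega\cdot\alpha\cdot\beta,\qquad F_{1,1}=f_0\,\one ,
\]
where the dots are products in $\Sym H$. There is no term $u^{-1}\omega$ in $F_{1,1}$. Indeed, $\psi_1$ is a boundary class on $\Mb_{1,1}$, so $\langle\one\psi\rangle_1$ is a multiple of the superdimension of $H$, which is zero.

Replace $P$ by $P+12a$, keeping $Q$ and $R$. The new splitting $s'$ agrees with $s$ on $\one,\alpha,\beta$, and
\[
s'(\omega)=s(\omega)-\epsilon'a\,u\,s(\one).
\]
Under $\Theta_s$, the element $u\,s(\one)$ acts as $\pm\hbar\,\partial/\partial\omega$. Hence
\[
\Theta_{s'}(F_{0,3})=\Theta_s\big(F_{0,3}\pm\tfrac12a\hbar\,\one\big).
\]
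The class $[e^{\mathcal S/\hbar}]$ does not depend on the splitting. Comparing coefficients of $\lambda$ in \eqref{F}, we find that $f_0$ changes by $\mp a/2$. So
\[
f_0=\kappa P+h(Q,R)
\]
for a constant $\kappa\neq0$ and some $h\in\C[Q,R,(Q^3-R^2)^{-1}]$.

The point $(a^2P,a^4Q,a^6R)$ gives the same curve and splitting as $(P,Q,R)$, with $\Omega$ replaced by $a^{-1}\Omega$. This multiplies $\omega$ by $a$, and by (I6) it multiplies $F_{1,1}$ by $a$. So $f_0$ has weight two. Thus $h(E_4,E_6)$ is a modular form of weight two for $SL_2(\mathbb Z)$, possibly with a pole at the cusp.

By \eqref{ch} at $t=0$ and by \eqref{div}, the Laurent series $y=\kappa E_2+h(E_4,E_6)$ satisfies
\[
y'''+24yy''-36(y')^2=0,\qquad{}'=q\partial_q .
\]
Suppose that $y$ has leading term $c_0q^{-m}$ with $m>0$. Then the left side has the nonzero term $-12m^2c_0^2q^{-2m}$, a contradiction. So $h(E_4,E_6)$ is holomorphic at the cusp. There are no nonzero holomorphic modular forms of weight two, so $h=0$.

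Now $y=\kappa(1-24q+\cdots)$. The coefficient of $q$ in the equation is $-24\kappa(1+24\kappa)$. Since $\kappa\ne0$, we get $\kappa=-1/24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{f0} and \eqref{div}, $f_k=\varphi_k$ on $T$ for $k=0,1,2$. So $p'=p$ in Proposition \ref{point}, which proves \eqref{eqB}.

Take $\theta=\prod\psi_i^{k_i}$. By Theorem \ref{A}, the left side of \eqref{eqB} is then a CEI. For the conjugate splitting it equals $\mathcal G_{g,\gamma,\theta}(E_2^*,E_4,E_6)$. This is an almost holomorphic modular form of the stated weight, which proves (1).

Its limit as $\bar\tau\to\infty$ is $\mathcal G_{g,\gamma,\theta}(E_2,E_4,E_6)$. This is the series \eqref{GW}, and it is also the CEI at $p(\tau)$. This proves (2).

An almost holomorphic modular form is determined by this limit \cite{KZ}. By Li's theorem, the BCOV correlator is an almost holomorphic modular form with the same weight and the same limit. This proves (3).
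\end{proof}

\subsection*{Scope}
We have not shown that the classes $\I_{g,n}$ are independent of the choices made in Lemma \ref{zig}. Theorems \ref{A} and \ref{B} hold for every choice.

Theorem \ref{B} compares pairings with tautological classes. By Poincar\'e duality, it gives equality of the even-degree classes themselves whenever the even cohomology of $\Mb_{g,n}$ is tautological. This holds, for instance, for $g=1$ and all $n$ \cite{Pe}. We do not claim equality of classes in general.

\end{document}
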